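# THE LENGTHS OF LONG LOOPS IN AN EQUILIBRIUM VORTEX TANGLE

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the thermal equilibrium of quantized vortices that interact by the full Biot–Savart law and reconnect at random where they meet. A cubic lattice regularizes the vortex core, and the total length of the lines is free to fluctuate. We prove that at every sufficiently high fixed temperature, in the thermodynamic limit, a positive fraction of the length lies in loops whose length is proportional to the volume. This fraction tends to one as the temperature grows, and loops of intermediate length carry a vanishing fraction. The relative lengths of the long loops obey the Poisson–Dirichlet law. Their mean distribution is $n(l)=1/l$, with both the exponent and the amplitude exactly equal to one.

PACS: **47.32.Cc, 67.40.Vs, 05.40.-a**

## 1 Introduction

A basic characteristic of a vortex tangle is the mean number $n(l)\,dl$ of loops with length between $l$ and $l+dl$. Kondaurova, Nemirovskii and Nedoboiko [1] simulated a tangle with the Biot–Savart interaction, a Langevin force and reconnections, and obtained $n(l)\sim l^{-0.93}$. Since the expected equilibrium law was $l^{-5/2}$, they counted this as evidence that equilibrium had not been reached. Later simulations [2] found a Gibbs distribution of the energy, in agreement with the Fokker–Planck analysis [3].

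The law $l^{-5/2}$ describes closed random walks in unbounded space. For loops that fill the available volume, sigma-model arguments [4,5] predict the Poisson–Dirichlet law, whose density is $1/l$. Simulations of a complex field with random reconnection show both ranges [6]. The appearance of long vortex lines at high temperature, proposed by Onsager and Feynman, has also been examined numerically [7].

Proofs are available for other loop models. They give the Poisson–Dirichlet law for the ideal Bose gas and related permutations [8], and macroscopic loops in reflection-positive models [9]. Klippel [11], building on the proof of order in the quantum Heisenberg ferromagnet [10], recently obtained the law for the interchange process in dimensions $d\ge3$. None of these models has the Biot–Savart interaction. To our knowledge, neither macroscopic loops nor their length distribution has been established for a vortex gas with it.

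Here we prove both for the lattice vortex gas at high temperature, keeping the interaction in full. Lemmas 2(a) and 3 and the induction in Lemma 5 adapt [10,11]. The idea of inserting a large uniform permutation at a random place comes from [11], and the binary trees of boxes come from correlated percolation [12].

The vortex gas brings new difficulties. Its lines form a random directed graph with holes, unbounded degrees and long-range interaction. We handle this with a variance inequality for pieces of loops (Lemma 2(b)), estimates that hold for a frozen vorticity field (Lemmas 4–6), and the insertion of one ring of large circulation (Lemma 1).

## 2 The problem statement and the stochastic dynamics

We work on the periodic lattice $(\mathbb Z/L\mathbb Z)^3$, with $L$ a power of two and $V=L^3$. Distances are measured in the maximum norm. The vorticity $J$ assigns an integer circulation $J_e$ to each oriented edge. It ranges over the group $\mathcal J$ generated by the unit circulations $\partial p$ around plaquettes, so it has zero divergence and zero mean. The Biot–Savart energy is

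$$H(J)=\tfrac12(J,GJ),\qquad G=(-\Delta)^{-1},\tag{1}$$

where $G$ acts on each Cartesian component. The energy unit is $\rho_s\kappa^2a_0$, with $a_0$ the lattice spacing. This is the vortex gas of the Villain model.

An edge carries $|J_e|$ numbered line elements, called *arcs*, directed along the circulation. An arc $a$ runs from $a^-$ to $a^+$. At a site $x$ the numbers of incoming and outgoing arcs are equal, say to $d_x$. Reconnection matches them by a uniformly random bijection, independently at different sites. The resulting permutation $\pi$ of the arcs is the *wiring*, and its cycles are the vortex loops. The equilibrium state at temperature $T$ is

$$\mathbb P(J,\pi)=Z^{-1}e^{-H(J)/T}\prod_x\frac1{d_x!}.\tag{2}$$

This state is reached by a lattice counterpart of the Langevin dynamics. Let each move $J\to J\pm\partial p$ occur at rate $\min(1,e^{-\delta H/T})$, and reconnect afresh at the four corners of $p$. The rates are bounded, the chain is irreducible, and it satisfies detailed balance for (2). Hence it converges to (2) from every initial state.

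Below $T\ge1$, and $C$ denotes absolute constants. Shifting the partition sum by $K\in\mathcal J$ gives

$$\mathbb E\,e^{(K,GJ)/T}=e^{(K,GK)/2T}.\tag{3}$$

Let $K$ be $h$ times the sum of the four plaquette circulations running along $e$. Then $(K,GJ)=hJ_e$ and $(K,GK)=4h^2$. Taking $h=\pm\lceil\sqrt T\rceil$, we obtain

$$\mathbb E\,e^{|J_e|/\sqrt T}\le C.\tag{4}$$

The squared Fourier transform of $\partial p$ is at most the symbol of $-\Delta$, so $(\partial p,G\partial p)\le1$. Given $J$ modulo $\mathbb Z\,\partial p$, the circulation on an edge of $p$ is therefore a discrete Gaussian of width at least $\sqrt T$. It takes no value with probability above $C/\sqrt T$. Among any $t$ edges one can select $t/13$ with no two on a common plaquette. Successive conditioning gives, for fixed $K\in\mathcal J$ and $1\le w\le\sqrt T/C$,

$$\mathbb P\big(|J_e+K_e|<2w\text{ on }t\text{ given edges}\big)\le(Cw/\sqrt T)^{t/13}.\tag{5}$$

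**Lemma 1.** *Let $\Gamma$ be the unit circulation around a square of side $r$, let $m$ be an integer, and put $\tau=m^2r^4/T$. The laws of the list of loop lengths for $J$ and for $J+m\Gamma$ differ in total variation by at most $(\tau^2e^\tau/V)^{1/2}$.*

*Proof.* Let $\Gamma_x$ be the translate of $\Gamma$ by $x$. The law of $J+m\Gamma_x$ has density

$$\rho_x=\exp\big[m(\Gamma_x,GJ)/T-m^2(\Gamma,G\Gamma)/2T\big].$$

By (3), $\mathbb E\rho_0\rho_x=e^{t(x)}$ with $t(x)=m^2(\Gamma,G\Gamma_x)/T$. Since $\Gamma$ is a sum of $r^2$ plaquettes, the Fourier transform of $t$ lies in $[0,\tau]$ and vanishes at zero. Thus $\sum t=0$, $|t|\le\tau$ and $\sum t^2\le\tau^2$. Consequently

$$\mathbb E\Big(V^{-1}\sum_x\rho_x-1\Big)^2=V^{-1}\sum_x\big(e^{t(x)}-1-t(x)\big)\le\tau^2e^\tau/V.$$

The law of the loop lengths for $J+m\Gamma_x$ does not depend on $x$. ∎

## 3 The method and the description of reconnections

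We write $\mathbb P_J$ for probability with the vorticity frozen. Lemmas 2 and 3 hold for any finite directed multigraph with equal in- and out-degree at each vertex.

**Marked arcs.** Let $S$ be a nonempty set of arcs, called *marks*, and let $W(S)$ be the union of the loops meeting $S$. Deleting the marks cuts these loops into at most $|S|$ paths, called *strands*.

On a union of loops $W$ consider the Markov walk that moves from an arc $a$ to a uniformly chosen arc of $W$ leaving $a^+$. Its transition matrix $P$ is doubly stochastic. For a function $f$ on $W$, let $F(x)$ be the mean of $f$ over the arcs of $W$ leaving $x$, or zero if there are none. Expanding the squares at each site gives

$$\mathcal E(f):=(f,(I-P)f)=\frac12\sum_{a\in W}\Big[(f(a)-F(a^-))^2+(f(a)-F(a^+))^2\Big].\tag{6}$$

If $f$ is the probability of hitting a set $A$ before a disjoint set $S$, then $\mathcal E(f)=\sum_{a\in A}(1-F(a^+))\le|A|$.

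**Lemma 2.** *Condition on $W(S)=W$.*

*(a) The first mark after a mark $a$ along its loop has the same law as the first mark reached by the Markov walk after leaving $a$.*

*(b) For a signed measure $\nu$ on $W\setminus S$,*

$$\mathbb E\Big[\sum_{\text{strands }\sigma}\nu(\sigma)^2\,\Big|\,W\Big]\le2\sup_{f|_S=0}\frac{\nu(f)^2}{\mathcal E(f)}.$$

*Proof.* Put $U=W\setminus S$. The conditional wiring on $W$ is a uniform wiring of $W$, conditioned to have no cycle inside $U$.

For a uniform wiring, viewed as a permutation matrix, every minor of $\pi$ has expectation equal to the same minor of $P$. Indeed, if two rows belong to arcs entering one vertex, both quantities vanish by antisymmetry. Otherwise the rows are independent, and multilinearity applies.

The determinant $\det(I-\pi_{UU})$ is the indicator of having no cycle in $U$. That event therefore has probability $\det(I-P_{UU})$. For marks $a,b$, the determinant

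$$\det\begin{pmatrix}I-\pi_{UU}&-\pi_{Ub}\\ \pi_{aU}&\pi_{ab}\end{pmatrix}$$

is the indicator that there is no such cycle and that $b$ is the first mark after $a$. Its expectation is

$$\det(I-P_{UU})\big[P_{ab}+P_{aU}(I-P_{UU})^{-1}P_{Ub}\big],$$

which proves (a).

For (b), consider the adjugate of $I-\pi_{UU}$. If there is no cycle, its $(y,z)$ entry is the indicator that $z$ equals or follows $y$ in one strand. Its quadratic form on $\nu$ is then at least $\frac12\sum_\sigma\nu(\sigma)^2$. If there is exactly one cycle, the entries are one on that cycle and zero elsewhere, so the form is nonnegative. With more cycles the adjugate vanishes.

Taking expectations bounds the left side of (b) by $2\nu(f)$, where $f=(I-P_{UU})^{-1}\nu$ on $U$ and $f=0$ on $S$. Finally, $\nu(f)=\mathcal E(f)$. ∎

**Lemma 3.** *Let $A,S'\subset S$. For $a\in A$, let $\Omega_a$ be the event that the first mark after $a$ belongs to $S'$. Then $\mathbb P_J(\bigcap_a\Omega_a)\le\prod_a\mathbb P_J(\Omega_a)$.*

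*Proof.* This follows from Lemma 2.1 of [11]; we include the entropy argument. A uniform permutation is a limit of products of independent fair two-wire switches. It therefore suffices to treat a network of such switches, with the marks cut open to form inputs and outputs.

Let $\gamma_1,\gamma_2,\dots$ be the paths starting in $A$. Assume that $\Omega=\bigcap\Omega_a$ has positive probability, and let $\mathbb Q$ be the law conditioned on it. Let $h_i$ be the relative entropy of the law of $\gamma_i$ under $\mathbb Q$ with respect to its original law. Let $h_i'$ be the conditional relative entropy given the earlier paths. Then $-\log\mathbb P_J(\Omega_i)\le h_i$ and $\sum h_i'\le-\log\mathbb P_J(\Omega)$. It remains to show that $h_i\le h_i'$.

Expand both by the chain rule along $\gamma_i$. Fix an initial segment that has just reached a switch for the first time. If an earlier path also uses this switch, flipping it exchanges the final parts of the two paths. This preserves $\Omega$, the segment, and the fact that an earlier path uses the switch. On this event the switch is therefore fair under $\mathbb Q$, and it contributes nothing to $h_i'$.

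On the complementary event, its contribution to $h_i'$ is the mean relative entropy of its conditional law with respect to a fair coin. By convexity, the term in $h_i$ is at most the term in $h_i'$. ∎

**Boxes.** Fix a power of two $\lambda\ge64$, chosen in Lemma 4, and a number $0<\epsilon\le\lambda^{-6}/e$. Put $w=\lfloor c_\epsilon\sqrt T\rfloor$, with $c_\epsilon$ chosen below. A *$k$-box* is a cube of side $\lambda^k$ in the standard tiling. Its *children* are the $(k-1)$-boxes inside it, and the $0$-boxes are sites.

- A site is *weak* if one of its six edges carries fewer than $2w$ arcs. A larger box is weak if at least two children are weak.
- Given $W$, a site that is not weak is *depleted* if one of its edges carries fewer than $w$ arcs of $W$. A larger box that is not weak is depleted if at least two children are depleted.
- A box is *good* if it is neither weak nor depleted.

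A good box has at most two children that are not good. Enlarging $W$ keeps good boxes good.

Fix a top level $j\ge1$ and a region $\Lambda$, either a cube made of $j$-boxes or the whole torus. A site is *admissible* if none of the boxes of levels $0,\dots,j$ containing it is weak. It is *anchored* if all these boxes are good. A set of sites is *sparse* if it has at most $2^j$ elements and at most $2^k$ in each $k$-box. Put $r_k=4(2\lambda)^k$.

A weak $k$-box contains a binary tree of weak boxes whose $2^k$ leaves form a sparse set. There are at most $\lambda^{6(2^k-1)}$ possible trees. By (5), we can choose $c_\epsilon>0$ so that any $t$ given sites are all weak with probability at most $\epsilon^t$. Hence, for $J$ and for any fixed shift $J+K$,

$$\mathbb P(\text{a given }k\text{-box is weak})\le p_k:=\epsilon e^{1-2^k},\qquad\sum_kp_k\le2\epsilon.\tag{7}$$

These bounds multiply for disjoint boxes.

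**Lemma 4.** *Suppose that all $j$-boxes of $\Lambda$ are good for $W$.*

*(a) Consider a lattice path in $\Lambda$ that meets only good boxes on the levels $k,\dots,j$. If its diameter is at least $\lambda^k$, it contains an anchored site. If its diameter is at least $r_k$, it contains $2^k$ anchored sites in different $k$-boxes.*

*(b) Suppose that $F$ vanishes on a path in $\Lambda$ of diameter at least $r_j$. Then $\sum_{x\in X}F(x)^2\le C\mathcal E(f)/w$ for every sparse set $X\subset\Lambda$ of anchored sites.*

*Proof.* (a) A subpath of diameter exactly $\lambda^k$ meets at most eight $k$-boxes. These have at most sixteen children that are not good. The subpath crosses at least $\lambda-1$ complete layers of children, so it crosses two consecutive layers free of those sixteen. This crossing has diameter at least $\lambda^{k-1}$. Induction on $k$ gives an anchored site. A path of diameter at least $r_k$ crosses $2^k$ disjoint double layers of $k$-boxes, and each crossing supplies such a site.

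(b) We use the discrete Sobolev inequality

$$\|u-\bar u\|_6\le C\|\nabla u\|_2.\tag{8}$$

It holds, with sums over sites and edges and with $C$ independent of the size, on cubes, on unions of two adjacent cubes, and on tori in three dimensions.

Put $F_x=F(x)$ for sites. For a larger good box $B$, let $F_B$ be the mean of $F_b$ over its good children. Let $D_k(\Omega)$ be the sum of $(F_b-F_{b'})^2$ over adjacent good $k$-boxes in a region $\Omega$. By (6), $D_0(\Lambda)\le4\mathcal E(f)/w$.

Let $B,B'$ be adjacent good $(k+1)$-boxes. Give each child that is not good the value of a nearest good child of the same box. A rectangular piece of the lattice with all sides at least two stays connected when two vertices are removed. Nearby good children are therefore joined by good paths of bounded length. So the filled-in function has squared gradient norm at most $CD_k(B\cup B')$.

By (8) and Hölder's inequality, $(F_B-F_{B'})^2\le C\lambda^{-1}D_k(B\cup B')$, with $C$ independent of $\lambda$. Sum over adjacent pairs and fix $\lambda$ large. Applying (8) also within a single box, we obtain

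$$D_{k+1}(\Omega)\le\tfrac18D_k(\Omega),\qquad(F_b-F_B)^2\le CD_k(B),\tag{9}$$

where $\Omega$ is a union of $(k+1)$-boxes and $b$ is a good child of $B$.

Let $B(x)$ be the $j$-box containing $x$. Telescoping over levels and using sparseness gives

$$\Big(\sum_{x\in X}(F(x)-F_{B(x)})^2\Big)^{1/2}\le C\sum_{k<j}\big(2^{k+1}D_k(\Lambda)\big)^{1/2}\le CD_0(\Lambda)^{1/2}.$$

Let $\bar F$ be the mean of $F_B$ over the $j$-boxes of $\Lambda$. By (8), $(F_B-\bar F)^2\le CD_j(\Lambda)\le C8^{-j}D_0(\Lambda)$. Hence $\sum_X(F-\bar F)^2\le CD_0(\Lambda)$.

Apply this also to the $2^j$ anchored sites given by (a) on the path where $F=0$. We get $2^j\bar F^2\le CD_0(\Lambda)$, and (b) follows. ∎

**Filling by marked loops.** For the rest of this section we make the following assumptions:

- $\log|\Lambda|\le2^{j-1}$, and no $j$-box of $\Lambda$ is weak;
- $S$ contains all arcs leaving the sites of some path in $\Lambda$ of diameter at least $r_j$;
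- $T\ge T_0(\epsilon)$, so that $w$ is as large as required.

Let $\mathcal G$ be the event that all $j$-boxes of $\Lambda$ are good for $W(S)$.

**Lemma 5.** *Let $X\subset\Lambda$ be a sparse set of admissible sites.*

*(a) Let $A$ be a set of arcs, each assigned to an endpoint in $X$, with at most two per site. Then $\mathbb P_J(A\cap W(S)=\emptyset)\le(4\epsilon)^{|A|}$.*

*(b) All sites of $X$ are depleted with probability at most $\epsilon^{|X|}$. A $k$-box of $\Lambda$ lying in no weak box of level at most $j$ is depleted with probability at most $p_k$. In particular, $\mathbb P_J(\mathcal G^c)\le|\Lambda|p_j\le\epsilon$.*

*Proof.* First, (a) implies (b) for the same $S$. At each site of $X$ in turn, choose a random edge and two random arcs on it that have not yet been chosen. At a depleted site, some edge has more than half of its arcs outside $W(S)$. For $w\ge6$, both chosen arcs are then outside with conditional probability at least $1/96$. Thus all sites of $X$ are depleted with probability at most $[96(4\epsilon)^2]^{|X|}\le\epsilon^{|X|}$. The bound for boxes follows by counting binary trees as in (7), since their leaves are admissible.

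We prove (a) by downward induction on $|S|$. It is trivial if $A$ is empty or meets $S$, which covers the case where every arc is marked. Otherwise (b) is available for the larger set $S\cup A$.

Put $W=W(S\cup A)$, and let $f$ be the probability that the Markov walk on $W$ hits $A$ before $S$. If $A$ misses $W(S)$, then the first mark of $S\cup A$ after each $a\in A$ lies in $A$. Lemmas 3 and 2(a) give

$$\mathbb P_J(A\cap W(S)=\emptyset)\le\prod_{a\in A}\mathbb E_JF(a^+)\le\Big(\frac1{|A|}\sum_{a\in A}\mathbb E_JF(a^+)\Big)^{|A|}.$$

By induction, all $j$-boxes are good for $W$ except with probability $\epsilon$. Each site of $X$ is anchored except with probability $2\epsilon$.

Suppose that all $j$-boxes are good, and let $A'$ consist of the arcs assigned to anchored sites. Each of their edges carries at least $w$ arcs of $W$. Lemma 4(b) and (6) yield

$$\sum_{a\in A'}F(a^+)^2\le C\mathcal E(f)/w\le C|A|/w.$$

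Since $F\le1$, the average above is at most $3\epsilon+Cw^{-1/2}\le4\epsilon$. ∎

**Lemma 6.** *Let $k\le j$, and let $y$ be an arc such that the ball of radius $3r_k$ about $y^-$ lies in $\Lambda$. Let $\mathcal G_{y,k}$ be the event that $\mathcal G$ holds and all boxes of levels $k,\dots,j$ meeting this ball are good. Each of the following events occurs together with $\mathcal G_{y,k}$ with probability at most $C2^{-k/2}$.*

*(a) The loop of $y$ avoids $S$ and reaches a distance greater than $r_k$ from $y^-$.*

*(b) A given arc $z$, with $\operatorname{dist}(y^+,z^-)>r_k$, follows $y$ in the same strand.*

*Proof.* We begin with a deterministic estimate. Suppose that $W\supset S$ has the goodness properties defining $\mathcal G_{y,k}$. Let $f$ be the probability of hitting an arc $z\notin S$ before $S$, so that $\mathcal E(f)\le1$. We allow $z$ to join nonadjacent sites. If $x$ is within distance $r_k+1$ of $y^-$ and farther than $r_k$ from $z^-$, then

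$$F(x)\le C2^{-k/2}.\tag{10}$$

To prove this, assume $F(x)>0$. Consider the sites reachable from $x$ along lattice arcs of $W$ while $F\ge F(x)$. They include $z^-$. Otherwise, the mean-value property at a maximum of $F$ among them would trap the walk in sites from which it never reaches $z$, contradicting $F>0$.

Hence $F\ge F(x)$ along a path from $x$ to distance $r_k$. By Lemma 4(a), this path contains a sparse set of $2^k$ anchored sites. Lemma 4(b) now gives (10).

For (b), apply Lemma 2(a) with marks $S\cup\{y,z\}$. Their loops contain $W(S)$, so goodness is inherited, and (10) applies with $x=y^+$.

For (a), reveal the loop forward from $y$ until it first reaches distance $r_k+1$. If the revealed path avoids $S$, replace it by a single arc $z$ with the same endpoints. The remaining wiring is uniform on the modified graph. On the event in question, the set $W(S\cup\{z\})$ of that graph contains the original $W(S)$, and the first mark after $z$ is $z$ itself. Lemma 2(a) and (10), with $x=z^+$, give the bound. ∎

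## 4 The results

Let $U_1,U_2,\dots$ be independent and uniform on $(0,1)$. The Poisson–Dirichlet law $\mathrm{PD}(1)$ is the law of the decreasing rearrangement of $U_1,(1-U_1)U_2,\dots$. It is the limit of the normalized cycle lengths of a large uniform permutation. Its points have mean density $dx/x$ on $(0,1)$ [13].

Choose any $\omega_L\to\infty$ with $\omega_L/V\to0$. Let $l_1\ge l_2\ge\dots$ be the lengths of the loops longer than $\omega_L$, followed by zeros. Let $M$ be their sum, and let $N$ be the total vortex length.

**Theorem.** *There are absolute constants $T_0,c>0$ such that, for each fixed $T\ge T_0$, the state (2) has the following properties as $L\to\infty$ through powers of two.*

*(i) $\mathbb P(M\ge c\sqrt T\,V)\to1$. Moreover, $\limsup_L\mathbb E(1-M/N)\to0$ as $T\to\infty$.*

*(ii) The sequence $(l_1/M,l_2/M,\dots)$ converges in law in $\ell^1$ to $\mathrm{PD}(1)$. It is asymptotically independent of $M/V$.*

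*(iii) For $0<\alpha_1<\alpha_2\le c\sqrt T$,*

$$\mathbb E\,\#\{i:\alpha_1V\le l_i\le\alpha_2V\}\longrightarrow\log\frac{\alpha_2}{\alpha_1}=\int_{\alpha_1V}^{\alpha_2V}\frac{dl}{l}.$$

*Proof.* We write "whp" for probability tending to one at fixed $T$. The symbol $\mathcal L$ denotes quantities bounded by a fixed power of $\log L$.

**Step 1. Scales and marks.** Choose the smallest integers $j_1,j_2$ and the smallest power of two $R$ such that

$$2^{j_1}\ge(\log\log L)^3,\qquad2^{j_2}\ge(\log L)^2,\qquad R\ge e^{(\log\log L)^2}.$$

Put $Q=[-R,R)^3$ and $m=\lfloor(\log L)^{1/4}\rfloor$. Note that $R$ exceeds every $\mathcal L$.

Let $\Gamma$ be the boundary of a square of side $r_{j_1}$ with a corner at the origin. Its length $g$ is at most a power of $\log\log L$. By Lemma 1 we may replace $J$ by $J+m\Gamma$, and we do so until Step 6. The added arcs number at most $\mathcal L$. By (4), whp every site has degree at most $\mathcal L$.

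Let $S_1$ consist of the arcs leaving sites of $\Gamma$. Obtain $S_2$ by adding the arcs leaving a straight segment of length $r_{j_2}$ that starts at the origin. Then $|S_2|\le\mathcal L$ whp. Write $W_i=W(S_i)$.

We apply Section 3 twice: to $S_1$ with $j=j_1$ and $\Lambda=[-2R,2R)^3$, and to $S_2$ with $j=j_2$ on the whole torus. By (7), its assumptions hold whp. By Lemma 5, the corresponding events $\mathcal G_1,\mathcal G_2$ also hold whp.

**Step 2. The set $W_2$ is large and contains almost all the length of the long loops.** Let $\phi$ be the fraction of sites that are not good for $W_2$. For fixed $t$, choose $t$ independent uniform sites. Whp they lie in different $j_2$-boxes. A site that is not good is either inadmissible, or admissible and depleted. Equation (7) and Lemma 5(b) give $\mathbb E\phi^t\le(3\epsilon)^t+o(1)$. As $t$ is arbitrary, $\phi\le1/2$ whp, and so

$$|W_2|\ge\tfrac32wV\quad\text{whp}.\tag{11}$$

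Apply Lemma 5(a) to single arcs. At inadmissible sites use (4), (7) and the Cauchy–Schwarz inequality. This gives

$$\mathbb E(N-|W_2|)\le C\sqrt{\epsilon T}\,V+o(V).\tag{12}$$

Now fix $k$. By (7) and Lemma 5(b), the additional requirement in $\mathcal G_{y,k}$ fails near a given edge with probability at most $C8^ke^{-2^k}+o(1)$. Consider the arcs outside $W_2$ whose loops reach farther than $r_k$ from them. By Lemma 6(a) and (4), their expected number is at most

$$C\sqrt T\,V\big[2^{-k/2}+(8^ke^{-2^k})^{1/2}\big]+o(V).$$

Any other arc outside $W_2$ on a loop longer than $\omega_L$ has more than $\omega_L$ arcs within distance $r_k$. By (4), the expected number of these arcs is $o(V)$. Let $L\to\infty$ and then $k\to\infty$. The loops outside $W_2$ that are longer than $\omega_L$ thus have total length $o(V)$ in probability.

**Step 3. Strands have the same share of $Q$ as of the torus.** Let $Y$ consist of the arcs of $W_2$ that start farther than $2r_{j_2}$ from the origin. This omits at most $\mathcal L$ arcs, including all marks. Let $Y_Q$ consist of those arcs of $Y$ that start in $Q$. Denote the uniform probability measures on these sets by $\mu$ and $\mu_Q$.

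Work on $\mathcal G_2$. Every $j_2$-box contains a good site, so $|Y_Q|\ge R^3/\mathcal L$. The loop of any $a\in Y$ meets $S_2$, and so reaches farther than $r_{j_2}$ from $a^-$. By Lemma 4(a), it joins $a$ to an anchored site within distance $\lambda^{j_2}$, through at most $\mathcal L$ arcs.

Let $B(a)$ be the $j_2$-box containing $a^-$. Using (6) along this path and then (9), we bound $(f(a)-F_{B(a)})^2$ by $\mathcal L$ times the part of $\mathcal E(f)$ within distance $\mathcal L$ of $a$. Summation gives

$$\sum_{a\in Y}(f(a)-F_{B(a)})^2\le\mathcal L\,\mathcal E(f).$$

Combine this with (8) on the torus of $j_2$-boxes. We obtain $\|f-\bar F\|_{\ell^6(Y)}^2\le\mathcal L\,\mathcal E(f)$. By Hölder's inequality, $\nu=\mu-\mu_Q$ satisfies

$$\nu(f)^2\le\mathcal L\,R^{-1}\mathcal E(f).$$

Given the vorticity, both $\nu$ and $\mathcal G_2$ are determined by $W_2$, so Lemma 2(b) applies. There are at most $\mathcal L$ strands. The Cauchy–Schwarz inequality therefore gives

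$$\sum_{\text{strands }\sigma\text{ of }S_2}|\mu(\sigma)-\mu_Q(\sigma)|\longrightarrow0\quad\text{in probability}.\tag{13}$$

**Step 4. The strands of $S_1$ are short and nearly exhaust $W_2$.** On $\mathcal G_1$, at least $(1-2\lambda^{-3})^{j_1}|Q|$ sites of $Q$ are good for $W_1$. By (4), the number $N_Q$ of all arcs starting in $Q$ is at most $j_1|Q|$ whp. Hence $N_Q/|Y_Q|\le2^{j_1/8}$ whp.

Apply Lemma 6 to $S_1$ with $k=j_1$. Every arc of $Y_Q\setminus W_1$ satisfies the event in part (a). Restricted to the high-probability events above, the expectation of $\mu_Q(W_2\setminus W_1)$ is at most $C2^{j_1/8-j_1/2}$.

Similarly, part (b) bounds the restricted expectation of $\sum_\sigma\mu_Q(\sigma)^2$, summed over the strands of $S_1$, by $C2^{j_1/4-j_1/2}+\mathcal L/R^3$. The last term covers pairs of nearby arcs. Both bounds tend to zero.

Apart from marks, the set $W_2\setminus W_1$ and each strand of $S_1$ are unions of strands of $S_2$. So (13) transfers the two estimates from $\mu_Q$ to $\mu$:

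$$\frac{|W_2\setminus W_1|}{|W_2|}\to0,\qquad\max_{\text{strands }\sigma\text{ of }S_1}\frac{|\sigma|}{|W_2|}\to0\quad\text{in probability}.\tag{14}$$

**Step 5. Reconnection at the origin.** Let $u$ be the sum of the original values $|J_e|$ over all edges touching $\Gamma$. By (4), $u\le m^{1/3}$ whp. Each edge of $\Gamma$ then carries at least $m-u$ arcs in the direction of $\Gamma$.

An arc entering $\Gamma$ from outside is followed by a complete turn around $\Gamma$, except with probability at most $u/(m-u)$. There are at most $u$ such arcs, so whp all of them are followed by a complete turn.

On this event every loop of $W_1$ passes through the origin. An excursion between successive visits to the origin consists of at most $2g+1$ marks and at most one strand of $S_1$. Let $t_1,\dots,t_d$ be the lengths of these excursions. Then $d\to\infty$, and (14) gives

$$\frac{\sum_it_i}{|W_2|}\to1,\qquad\frac{\max_it_i}{\sum_it_i}\to0\quad\text{in probability}.$$

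The excursions do not depend on the matching at the origin. Given the excursions, this matching joins them according to a uniform permutation of $d$ objects.

Condition also on the cycle type of the permutation. A cycle of $q$ objects is a uniform sample of $q$ excursions. Its share of $\sum t_i$ has mean $q/d$ and variance at most $\max t_i/\sum t_i$. The shares of any fixed number of largest cycles are therefore asymptotically equal to their values of $q/d$.

The limit $\mathrm{PD}(1)$ has total mass one. It follows that the ordered loop lengths of $W_2$, divided by $|W_2|$, converge to it in $\ell^1$. Since the argument is conditional on the $t_i$, the limit is asymptotically independent of $|W_2|/V$.

**Step 6. Completion.** By Step 5 and (11), the loops of $W_2$ of length at most $\omega_L$ carry a vanishing fraction of $W_2$. Together with Step 2, this gives $M/|W_2|\to1$ in probability. Taking $\epsilon=\lambda^{-6}/e$ proves (ii) and the first part of (i), with absolute $c$ and $T_0$.

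In particular $N\ge c\sqrt T\,V$ whp. For any smaller $\epsilon$ and $T\ge T_0(\epsilon)$, equation (12) now gives $\limsup_L\mathbb E(1-M/N)\le C\sqrt\epsilon$. This completes (i). These statements concern only loop lengths, so by Lemma 1 they hold without the added ring.

By (4), $N/V$ has bounded second moment. Along subsequences, $(l_i/V)$ therefore converges to $\Theta$ times an independent $\mathrm{PD}(1)$ sequence, where $\Theta\ge c\sqrt T$. Given $\Theta$, the mean number of its points in $[\alpha_1,\alpha_2]$ is $\log(\alpha_2/\alpha_1)$. The count in (iii) is at most $N/(\alpha_1V)$, so it is uniformly integrable and its expectation converges. ∎

## 5 CONCLUSION

At high temperature the equilibrium lattice vortex gas has macroscopic loops with the distribution $n(l)=1/l$. Their relative lengths do not depend on the temperature. Apart from a vanishing fraction, all the remaining length belongs to loops of bounded size. This proves the prediction of [4,5] for long loops in the presence of the full Biot–Savart interaction.

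A slope close to $-1$, such as the value $-0.93$ of [1], is thus what equilibrium gives for the long loops of a dense tangle. It is not by itself evidence against equilibrium. The theorem does not show that this particular simulation had equilibrated, since it used continuous filaments in unbounded space.

The proof needs a lattice core and a high temperature. It does not reach the transition point, establish the exponent $5/2$ for shorter loops, or show that $M/V$ has a nonrandom limit.
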